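\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Rm{\mathbb R}
\def\Cm{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dX}{\partial X}
\newcommand{\Mf}{\mathfrak M}
\newcommand{\df}{\mathfrak d}
\newcommand{\Pc}{\mathcal P}
\newcommand{\tc}{\tilde c}

\title{Reconstruction of the sound speed and of the optical coefficients in photo-acoustic tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Photo-acoustic tomography recovers optical coefficients from internal functionals, which are usually computed under the assumption that the sound speed is known. We remove this assumption. For almost every initial pressure of a given finite smoothness, one boundary measurement over a finite time determines the lens data of any non-trapping sound speed. It determines both the speed and the initial pressure when the speed is simple, with H\"older stability, and also when $n\geq3$ and the speed admits a convex foliation. Moreover, almost every illumination generates such an initial pressure in \emph{all} smooth optical media. Finitely many illuminations therefore stably determine a simple sound speed, an anisotropic diffusion tensor and an absorption coefficient. If all illuminations are used, the sound speed is determined without any geometric hypothesis.
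\end{abstract}

\section{Introduction}
\label{sec:intro}

Photo-acoustic tomography (PAT) is modeled by the coupled equations
\begin{align}
Lu:=-\nabla\cdot\gamma\nabla u+\sigma u&=0\ \mbox{ in }X, &&u=f\ \mbox{ on }\dX,\label{eq:opt}\\
(\partial_t^2-c^2\Delta)p&=0\ \mbox{ in }\Rm\times\Rm^n, &&p(0)=H,\quad\partial_tp(0)=0,\label{eq:wave}
\end{align}
with $H=\Gamma\sigma u$ in $X$ and $H=0$ elsewhere. Here $X\subset\Rm^n$, $n\geq2$, is a bounded domain whose boundary is smooth and has positive principal curvatures. A \emph{speed} is a positive function $c\in C^\infty(\Rm^n)$ equal to $1$ outside $X$. An \emph{optical medium} is a triple $(\gamma,\sigma,\Gamma)$, real and smooth on $\bar X$, with $\gamma$ a symmetric positive definite tensor and $\sigma,\Gamma>0$. One chooses the illumination $f$ and records $p$ on $(0,T)\times\dX$.

Bal and Uhlmann \cite{BU} showed that finitely many internal functionals $H$ stably determine $(\gamma,\sigma)$ when $\Gamma$ is known. To compute these functionals from the recorded pressure one needs $c$, which is itself a property of the tissue. Our objective is to recover $c$ from the same data.

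If one of $c$ and $H$ is known, the recovery of the other is well understood \cite{SU1,SU2}. Whether one measurement determines both is a long-standing question \cite{KK,SU3}. The positive answers that we know of require special structure: radial symmetry \cite{FH}, harmonicity or independence of one variable \cite{LU,KM}, monotonicity or piecewise constant speeds \cite{KU}, or one space dimension \cite{Fe}. Spectral methods recover a potential together with the initial data \cite{FK}. Several illuminations were used in a numerical study \cite{DRV} and in a linearized sectional model \cite{KS}. On the negative side, the linearization of the problem at a smooth pair $(c,H)$ is unstable in every scale of Sobolev spaces \cite{SU3}.

We prove uniqueness and H\"older stability for the nonlinear problem, in every dimension $n\geq2$, for all simple speeds and almost all $H$. The mechanism is as follows. The pressure is even in time, so that the high frequency content of $H$ along a ray is recorded at both ends of that ray. For a typical $H$, different rays carry different signals. A wrong speed pairs the wrong ends, and is thus incompatible with the data whatever initial pressure accompanies it.

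Several ingredients have precedents. Zhang and Anastasio \cite{ZA} proposed the two-fold redundancy of PAT data as a source of travel times. Helin, Lassas and Oksanen \cite{HLO} used Gaussian beams to obtain lens data from one \emph{known} pseudorandom source. In \cite{HLOS} the source is an unknown white noise acting for all times. Single realizations of random fields also appear in \cite{LPS,SRM}. In the present paper the source is unknown and acts only at $t=0$, the observation time is finite, and nothing statistical is assumed about the competing source. Our use of small ball estimates and nets is modeled on prevalent embedding theorems \cite{HK}. The last geometric step is a quantitative form of Croke's volume proof \cite{Cr} of Mukhometov's theorem \cite{Mu}.

The results are stated in section \ref{sec:main} and proved in sections \ref{sec:local} and \ref{sec:global}. Section \ref{sec:appli} treats the full problem \eqref{eq:opt}--\eqref{eq:wave}. We do not decide whether one measurement suffices for \emph{every} nonzero $H$.

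\section{Main results}
\label{sec:main}

\paragraph{Measurement operator.} A \emph{source} is a real function $H\in L^2(X)$, extended by zero. We work with $q(t)=\int_0^tp(t')\,dt'$. This is the finite energy solution of the wave equation with Cauchy data $(0,H)$, and it is odd in $t$. We set
\[
\Mf_T(c,H)=q|_{(0,T)\times\dX},\qquad
\delta=\|\Mf_T(c,H)-\Mf_T(\tc,\tilde H)\|_{L^2((0,T)\times\dX)}.
\]
Thus $\delta$ is at most $T$ times the $L^2$ distance between the two recorded pressures. We write $\tc\in\mathfrak X_{m,M}$ if $\tc$ is a speed with $\|\tc\|_{C^m}+\|1/\tc\|_{L^\infty}\leq M$.

\paragraph{Lens data.} Let $\Phi^t$ be the Hamiltonian flow of $c(x)|\xi|$. Its trajectories on $\{c|\xi|=1\}$, the \emph{rays}, project to the unit speed geodesics of $g=c^{-2}dx^2$. Let $T_0(c)$ be the supremum of the lengths of geodesic segments in $\bar X$. With $\nu$ the outer normal, put
\[
Z=\{(y,\eta):\ y\in\dX,\ |\eta|=1,\ \eta\cdot\nu(y)\leq0\},
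\]
and let $\tau(z)$ be the time at which the ray from $z\in Z$ leaves $\bar X$. Objects attached to $\tc$ carry a tilde. For $T>T_0(c)$ we define
\begin{equation}\label{eq:D}
D(z)=|\Phi^Tz-\tilde\Phi^Tz|,\qquad \df(c,\tc)=\max_{z\in Z}D(z).
\end{equation}
Rays are straight outside $X$. Hence $\df(c,\tc)=0$ if and only if the two speeds have the same \emph{lens data}, that is, the same exit times, points and directions.

We use two geometric conditions on $c$.
\begin{itemize}
\item[(S)] Every geodesic segment in $\bar X$ minimizes length. This holds if $g$ is simple on $\bar X$.
\item[(F)] $n\geq3$, and $g$ satisfies the foliation condition of \cite{SUV}: up to a set with empty interior, $\bar X$ is swept out by the strictly convex regular level sets of a smooth function, starting from $\dX$.
\end{itemize}
Condition (F) allows conjugate points. Neither condition is imposed on $\tc$.

\paragraph{Main results.} The Gaussian measures below may have any mean.

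\begin{theorem}\label{thm:main}
For every integer $s\geq1$ there exist $m$ and $\theta>0$, depending only on $n$ and $s$, with the following property. Consider either of two situations.
\begin{itemize}
\item[{\rm(a)}] $H$ is drawn from a Gaussian measure on $L^2(X)$ whose Cameron--Martin space contains $H^s_0(X)$.
\item[{\rm(b)}] $f$ is drawn from a Gaussian measure on $H^{1/2}(\dX)$ whose Cameron--Martin space contains $H^s(\dX)$, and $H=\Gamma\sigma u$ with $u$ given by \eqref{eq:opt}.
\end{itemize}
Then the following holds outside one null set, for all speeds $c$, all $T>T_0(c)$ and, in case {\rm(b)}, all optical media. For each $M$ there is a constant $C$ such that, for all $\tc\in\mathfrak X_{m,M}$ and all sources with $\|\tilde H\|_{L^2}\leq M$,
\begin{equation}\label{eq:stablens}
\df(c,\tc)\leq C\delta^\theta.
\end{equation}
If $c$ satisfies {\rm(S)}, then also
\begin{equation}\label{eq:stabmain}
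\|c-\tc\|_{C^1}+\|H-\tilde H\|_{H^{-1}(\Rm^n)}\leq C\delta^\theta.
\end{equation}
If $c$ satisfies {\rm(S)} or {\rm(F)}, then $\Mf_T(c,H)=\Mf_T(\tc,\tilde H)$ implies $(c,H)=(\tc,\tilde H)$ for every speed $\tc$ and every source $\tilde H$.
\end{theorem}

The constant $C$ depends on $H$, $c$, $T$ and $M$. For an example in case (a), take
\[
H=H_0+a\sum_j\kappa_j^{-s/2}\zeta_je_j,\qquad s>n/2,
\]
where $H_0$ is any source, $a\neq0$, $(\kappa_j,e_j)$ are the Dirichlet eigenpairs of $X$, and the $\zeta_j$ are independent standard normal variables. The perturbation of $H_0$ can be made as small as we wish in any given $C^k$ norm.

Case (b) involves no genericity assumption on the unknowns. It provides one illumination that works for all media. That illumination may be taken positive and of class $C^k$, because the analogous series on $\dX$, with $s$ large and mean $1$, has these properties with positive probability.

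For uniqueness alone, the source may be infinitely smooth.

\begin{theorem}\label{thm:smooth}
Let $c$ satisfy {\rm(S)} or {\rm(F)} and let $T>T_0(c)$. In the Fr\'echet space of real functions in $C^\infty(\Rm^n)$ supported in $\bar X$, there is a dense $G_\delta$ set of $H$ with the following property. If $\tc$ is a speed with $T_0(\tc)<T$, $\tilde H$ is a source, and $\Mf_T(c,H)=\Mf_T(\tc,\tilde H)$, then $(c,H)=(\tc,\tilde H)$.
\end{theorem}

With redundant data, the speed may be arbitrary, and in particular trapping.

\begin{theorem}\label{thm:all}
Let $c,\tc$ be any two speeds. Fix an optical medium and let $H_f$ be the source generated by $f$. Suppose that for each real $f\in C^\infty(\dX)$ there is a source $\tilde H_f$ such that $\Mf_T(c,H_f)=\Mf_T(\tc,\tilde H_f)$ for all $T>0$. Then $c=\tc$ and $H_f=\tilde H_f$ for all $f$.
\end{theorem}

\paragraph{Reconstruction of the optical coefficients.} Combining Theorem \ref{thm:main} with \cite{BU}, we recover the coefficients from the data that are actually recorded.

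\begin{corollary}\label{cor:qpat}
Let $f_0$ be an illumination as in Theorem \ref{thm:main}{\rm(b)}. Let $c$ satisfy {\rm(S)}, let $T>T_0(c)$, and let $(\gamma,\sigma,\Gamma)$ be an optical medium. There are smooth illuminations $f_1,\ldots,f_I$ and $\theta'>0$ such that
\[
\|(c,\gamma,\sigma)-(\tc,\tilde\gamma,\tilde\sigma)\|_{L^\infty(X)}
\leq C\Big(\sum_{j=0}^I\|\Mf_T(c,H_{f_j})-\Mf_T(\tc,\tilde H_{f_j})\|_{L^2}\Big)^{\theta'}.
\]
Here $\tc\in\mathfrak X_{m,M}$, and $\tilde H_f$ is generated by any optical medium $(\tilde\gamma,\tilde\sigma,\Gamma)$ with $C^m$ norm at most $M$, with $\tilde\gamma,\tilde\sigma\geq1/M$, and with $\tilde\gamma=\gamma$ on $\dX$.
\end{corollary}

\section{Local reconstruction}
\label{sec:local}

In this section we compare the two speeds along one ray.

\subsection{Wave packets}

For $R\geq1$, let $\Pc_R$ be the set of $\pi=(y,\eta,Q,P)$ such that:
\begin{itemize}
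\item $y,\eta\in\Rm^n$, $|y|\leq R$ and $R^{-1}\leq|\eta|\leq R$;
\item $Q$ is a complex symmetric matrix with $|Q|\leq R$ and $\Im Q\geq R^{-1}$;
\item $P(h,v)$ is a polynomial on $\Rm\times\Rm^n$ whose degree and coefficients are bounded by $R$, and $P(0,\cdot)$ is a constant of modulus at least $R^{-1}$.
\end{itemize}
This is a compact subset of a finite dimensional space. We call $z_\pi=(y,\eta)$ the center of $\pi$ and set
\[
\varphi_{\pi,\lambda}(x)=\lambda^{n/4}P\big(\lambda^{-1/2},\lambda^{1/2}(x-y)\big)\,
e^{i\lambda[\eta\cdot(x-y)+\frac12Q(x-y)\cdot(x-y)]}.
\]

Let $K$ be large and $\lambda,\lambda'\in[K,2K]$. Write $\varphi=\varphi_{\pi,\lambda}$ and $\varphi'=\varphi_{\pi',\lambda'}$. A quantity is \emph{negligible} if it is $O(K^{-N})$ for every $N$, uniformly on $\Pc_R$. The function $\varphi$ is negligible at distance at least $\frac12K^{-2/5}$ from $y$. Within distance $3K^{-2/5}$ of $y$, the derivatives of order $j$ of $e^{-i\lambda\eta\cdot x}\varphi$ are $O(K^{n/4+3j/5})$. Integration by parts gives:
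\begin{itemize}
\item[(O1)] $\int_{\Rm^n}\varphi\,\overline{\varphi'}$ is negligible if $|y-y'|\geq K^{-2/5}$ or $|\lambda\eta-\lambda'\eta'|\geq K^{2/3}$.
\end{itemize}
If $y\in\dX$, let the subscript $\top$ denote projection on the tangent plane at $y$. Near $y$, the boundary is the graph over that plane of a function that is $O(|x-y|^2)$. The same argument therefore gives:
\begin{itemize}
\item[(O2)] $\int_{\dX}\varphi\,\overline{\varphi'}$ is negligible if $|y-y'|\geq K^{-2/5}$ or $|\lambda\eta_\top-\lambda'\eta'_\top|\geq K^{2/3}$.
\end{itemize}
By scaling, for $s\geq0$,
\begin{equation}\label{eq:norms}
\|\varphi\|_{L^2(\Rm^n)}\gtrsim1,\qquad\|\varphi\|_{H^s(\Rm^n)}\lesssim K^s,\qquad\|\varphi\|_{H^s(\dX)}\lesssim K^{s+1/4}.
\end{equation}
Finally, if $y\in\dX$ and $|\eta_\top|\geq K^{-1/4}$, then
\begin{equation}\label{eq:bnorms}
\|\varphi\|_{L^2(\dX)}^2\gtrsim K^{1/2},\qquad\|\varphi\|_{H^{-1/2}(\dX)}\lesssim K^{1/4}(K|\eta_\top|)^{-1/2}.
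\end{equation}
Indeed, after a fixed cutoff, the trace in graph coordinates $x'$ has the form $K^{n/4}a(K^{1/2}x')e^{i\lambda\eta_\top\cdot x'}$, with $a$ in a bounded subset of the Schwartz class.

\subsection{The two ends of a ray}

The difference $q-\tilde q$ solves the free wave equation outside $X$, with zero Cauchy data. The estimate for $L^2$ Dirichlet data in \cite{LLT}, applied in a large ball minus $\bar X$, and the oddness in $t$ yield
\begin{equation}\label{eq:ext}
\sup_{|t|\leq T}\Big(\|q-\tilde q\|_{L^2(\Rm^n\setminus\bar X)}+\|\partial_t(q-\tilde q)\|_{H^{-1}(\Rm^n\setminus\bar X)}\Big)\leq C\delta.
\end{equation}

We recall the construction of Gaussian beams \cite{Ra}. Given $N$ and a ray $(x(t),\xi(t))$, $|t|\leq T$, there are functions
\begin{gather*}
w=\lambda^{n/4}\chi(x-x(t))\,e^{i\lambda\psi}\sum_{j}\lambda^{-j}a_j,\\
\psi=\xi(t)\cdot(x-x(t))+\tfrac12Q(t)(x-x(t))\cdot(x-x(t))+O(|x-x(t)|^3),
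\end{gather*}
such that
\begin{equation}\label{eq:beam}
\sup_{|t|\leq T}\|(c^{-2}\partial_t^2-\Delta)w\|_{L^2}\leq C\lambda^{-N}.
\end{equation}
The sum is finite, and $\chi$ is a cutoff near $0$ with support as small as we wish. The functions $\psi$ and $a_j$ are polynomials in $x-x(t)$. Their coefficients solve ordinary differential equations that involve finitely many derivatives of $c$ at $x(t)$. These coefficients may be prescribed at one time, subject to $\Im Q>0$ and $a_0(t,x(t))\neq0$, and both conditions persist. For some $m=m(n,N)$, which we take at least $6$, all bounds are uniform for speeds in $\mathfrak X_{m,M}$ and for compact sets of prescribed data.

\begin{lemma}\label{lem:ends}
Fix $N$, $M$, a speed $c$ and $T>T_0(c)$, and let $m=m(n,N)$. There are $\eps_0,R,C>0$ with the following property. Let $\tc\in\mathfrak X_{m,M}$, let $z\in Z$ satisfy $D(z)\leq\eps_0$, and let $0\leq t_0\leq\tau(z)$. Then there exist $\pi,\pi'\in\Pc_R$ with $z_\pi=\Phi^{t_0}z$ and
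\begin{equation}\label{eq:centers}
R^{-1}D(z)\leq|z_\pi-z_{\pi'}|\leq RD(z),\qquad\big||\eta|-|\eta'|\big|\leq R|y-y'|,
\end{equation}
such that, for all sources $H,\tilde H$ and all $\lambda\geq1$,
\begin{equation}\label{eq:key}
\Big|\int H(\varphi_{\pi,\lambda}-\varphi_{\pi',\lambda})\,dx\Big|\leq C\lambda\delta+C\lambda^{-N}(\|H\|_{L^2}+\|\tilde H\|_{L^2}).
\end{equation}
\end{lemma}

\begin{proof}
Since $T>T_0(c)$ and $X$ is strictly convex, the ray $t\mapsto\Phi^{t+t_0}z$ is at a distance from $X$ bounded below at $t=-T$ and for $t\geq T-t_0$. Let $w$ be a beam for $c$ along this ray, with fixed data at $t=-T$. Let $\tilde w$ be the beam for $\tc$ with the same data at $t=-T$. It follows the ray $\tilde\Phi^{t+t_0}z$.

If $\eps_0$ is small, this second ray also stays away from $X$ for $T-t_0\leq t\leq T$. Hence $\tilde\Phi^{T+t_0}z=\Phi^{t_0}\tilde\Phi^Tz$. Let $w'$ be the beam for $c$ with the same data as $\tilde w$ at $t=T$. We use one small cutoff $\chi$ for all three beams. Then $w=\tilde w$ near $t=-T$ and $w'=\tilde w$ near $t=T$, and at these times they are supported outside $\bar X$.

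Consider the pairing
\[
\Omega_t(q,w)=\int c^{-2}(w\,\partial_tq-q\,\partial_tw)\,dx,
\]
and define $\tilde\Omega_t$ with $\tc$ in place of $c$. By \eqref{eq:beam}, the quantities $\Omega_t(q,w)$, $\Omega_t(q,w')$ and $\tilde\Omega_t(\tilde q,\tilde w)$ are constant in $t$, up to the last term in \eqref{eq:key}. At $t=\pm T$ we may exchange $q$ and $\tilde q$ at the cost $C\lambda\delta$, by \eqref{eq:ext}. Up to these errors,
\[
\Omega_0(q,w)\approx\Omega_{-T}(q,w)\approx\tilde\Omega_{-T}(\tilde q,\tilde w)\approx\tilde\Omega_{T}(\tilde q,\tilde w)\approx\Omega_T(q,w')\approx\Omega_0(q,w').
\]
The two extreme terms are $\int Hc^{-2}w(0)$ and $\int Hc^{-2}w'(0)$.

In $c^{-2}w(0)$, set $h=\lambda^{-1/2}$ and $x=y+hv$. Expand the amplitude, and the exponential of the terms of degree at least three in the phase, to order $h^{2N}$. This gives $c^{-2}w(0)=\varphi_{\pi,\lambda}+O_{L^2}(\lambda^{-N})$, with $\pi\in\Pc_R$ independent of $\lambda$. The same applies to $w'$, and \eqref{eq:key} follows.

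The centers are $\Phi^{t_0-T}\Phi^Tz$ and $\Phi^{t_0-T}\tilde\Phi^Tz$. The flow is bi-Lipschitz, and $c(y)|\eta|=c(y')|\eta'|=1$. This gives \eqref{eq:centers}.
\end{proof}

\subsection{Sources that separate rays}

For a large integer $K$ we set, once and for all,
\[
\eps=K^{-1/8},\qquad J=\lfloor K^{1/40}\rfloor,\qquad\lambda_k=K+kK^{3/4},\quad1\leq k\leq J.
\]
Note that $|\lambda_k-K|\leq K^{31/40}$. A pair $\pi,\pi'\in\Pc_R$ is \emph{admissible} if
\[
R^{-1}\eps\leq|z_\pi-z_{\pi'}|\leq R\eps,\qquad\big||\eta|-|\eta'|\big|\leq R|y-y'|,
\]
and if it is of one of the following two types:
\begin{itemize}
\item \emph{interior}: ${\rm dist}(y,\Rm^n\setminus X)\geq R^{-1}\eps^{1/2}$;
\item \emph{boundary}: $y\in\dX$, $|\eta\cdot\nu(y)|\geq R^{-1}\eps^{1/2}$ and $|\eta_\top|\geq R^{-1}\eps^{1/2}$.
\end{itemize}
For such a pair we write
\[
\ell_k(H)=\int_XH(\varphi_{\pi,\lambda_k}-\varphi_{\pi',\lambda_k})\,dx.
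\]

\begin{definition}
Let $\kappa$ be a positive integer. A source $H$ is \emph{$\kappa$-separating} if the following holds for at least one of the two types. For every $R$ and all $K\geq K_0(R,H)$, every admissible pair of that type satisfies $\max_k|\ell_k(H)|\geq K^{-\kappa}$.
\end{definition}

This property does not involve any speed.

\begin{lemma}\label{lem:lens}
Let $H$ be $\kappa$-separating, $T>T_0(c)$ and $m=m(n,\kappa+1)$. For $\tc\in\mathfrak X_{m,M}$ and $\|\tilde H\|_{L^2}\leq M$ we have
\[
\df(c,\tc)\leq C\delta^{1/(16(\kappa+1))}.
\]
\end{lemma}

\begin{proof}
Let $K$ be large and suppose that $D(y,\eta_1)\geq\eps^{1/2}$ for some $(y,\eta_1)\in Z$. The function $D$ is uniformly Lipschitz and vanishes at directions tangent to $\dX$. Rotate $\eta_1$ toward the tangent plane, along a great circle on which $|\eta_\top|$ increases. Then $D\geq\eps^{1/2}/2$ on an initial arc of length $\gtrsim\eps^{1/2}$. Further on, we reach a point $z=(y,\eta)\in Z$ with
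\[
D(z)=\eps,\qquad|\eta_\top|\gtrsim\eps^{1/2}.
\]

Let $\varrho$ be the greatest depth in $X$ of the segment $y+t\eta$, $0\leq t\leq T$. At depth $r$, the functions $c-1$, $\tc-1$ and their gradients are $O(r^2)$. By Gronwall's inequality, both rays from $z$ stay within $C\varrho^2$ of the free ray. Therefore $\varrho\gtrsim\eps^{1/2}$. Since $X$ is convex, $\varrho\leq T|\eta\cdot\nu|$, so that $|\eta\cdot\nu|\gtrsim\eps^{1/2}$.

Now apply Gronwall's inequality only up to the first time $t_1$ at which the segment reaches the depth $a\eps^{1/2}$, with $a>0$ a small constant. It shows that $\Phi^{t_1}z$ lies at depth $\gtrsim\eps^{1/2}$.

We apply Lemma \ref{lem:ends} with $N=\kappa+1$. The choice $t_0=0$ gives an admissible pair of boundary type, and $t_0=t_1$ gives one of interior type. In both cases $R$ is independent of $K$ and $\tc$. Using the type for which $H$ is separating, we find
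\[
K^{-\kappa}\leq CK\delta+CK^{-\kappa-1}.
\]
Thus, for $K\geq K_1$, the inequality $\df\geq K^{-1/16}$ implies $\delta\gtrsim K^{-\kappa-1}$. If $\df>0$, take $K=\max(K_1,\lceil\df^{-16}\rceil)$. Since $\df$ is bounded, $K\lesssim\df^{-16}$, and the result follows.
\end{proof}

\section{Global reconstruction}
\label{sec:global}

We show that the sources in Theorem \ref{thm:main} are almost surely $(s+2)$-separating. We then pass from the lens data to $c$ and $H$.

\subsection{Random sources}
\label{sec:random}

\begin{lemma}\label{lem:ball}
Let $\zeta$ be a real Gaussian vector, of any mean, with Cameron--Martin space $\mathcal H$. Let $l_1,\ldots,l_J$ be continuous complex-valued linear functionals. Suppose that $\sum b_kl_k$ has norm at least $\rho$ on the complexification of $\mathcal H$ whenever $b\in\Cm^J$ and $\max|b_k|=1$. Then
\[
\mathbb P\big(\max_k|l_k(\zeta)|\leq r\big)\leq(2Jr/\rho)^J.
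\]
\end{lemma}

\begin{proof}
Let $V(b)$ be the variance of $Y_b=\Re\sum b_kl_k(\zeta)$, a quadratic form on $\Cm^J=\Rm^{2J}$. By hypothesis, $V(b)+V(ib)\geq\rho^2|b|^2/J$. A real subspace of dimension greater than $J$ contains a complex line. Hence $V$ has at least $J$ eigenvalues that are at least $\rho^2/(2J)$.

For the corresponding orthonormal eigenvectors $b$, the variables $Y_b$ are independent and have densities bounded by $\sqrt{J/\pi}\,/\rho$. On the event in question, each of them satisfies $|Y_b|\leq\sqrt J\,r$.
\end{proof}

\begin{lemma}\label{lem:a}
In case {\rm(a)} of Theorem \ref{thm:main}, $H$ is almost surely $(s+2)$-separating.
\end{lemma}

\begin{proof}
Fix an integer $R$ and an admissible pair of interior type. By (O1), $\varphi_{\pi,\lambda_k}$ has a negligible inner product with $\varphi_{\pi,\lambda_l}$ for $l\neq k$. It also has a negligible inner product with every $\varphi_{\pi',\lambda_l}$. Indeed, if $|y-y'|<K^{-2/5}$, then $|\eta-\eta'|\gtrsim\eps$, and so $|\lambda_k\eta-\lambda_l\eta'|\gtrsim K^{7/8}$.

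Let $\max_l|b_l|=|b_k|=1$. Test $\sum b_l\ell_l$ on $\chi\overline{\varphi_{\pi,\lambda_k}}$, where $\chi\in C_c^\infty(X)$ is a cutoff around $y$ at scale $\eps^{1/2}/R$. By \eqref{eq:norms}, the result has modulus $\gtrsim1$, while the test function has $H^s$ norm $\lesssim K^s$. The inclusion of $H^s_0(X)$ in $\mathcal H$ is continuous, by the closed graph theorem. Thus Lemma \ref{lem:ball} applies with $\rho\gtrsim K^{-s}$, and for large $K$
\begin{equation}\label{eq:prob}
\mathbb P\big(\max_k|\ell_k(H)|\leq2K^{-s-2}\big)\leq e^{-J}.
\end{equation}

Choose a $K^{-s-4}$-net in the set of admissible pairs of interior type. It has $O(K^C)$ points. By the Borel--Cantelli lemma, almost surely, the event in \eqref{eq:prob} occurs at no point of the net once $K$ is large.

The map $\pi\mapsto\varphi_{\pi,\lambda_k}\in L^2$ has Lipschitz constant $O(K)$. Replacing a pair by a nearest point of the net therefore changes $\ell_k(H)$ by $O(K^{-s-3}\|H\|_{L^2})$. This proves the required bound for all pairs. We conclude by intersecting over $R$.
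\end{proof}

\subsection{Random illuminations}

The source $H_f$ is smooth inside $X$, but the roughness of $f$ survives in a boundary layer. We detect it with packets of boundary type.

\begin{lemma}\label{lem:b}
In case {\rm(b)} of Theorem \ref{thm:main}, almost surely, $H_f$ is $(s+2)$-separating for every optical medium.
\end{lemma}

\begin{proof}
Put $\mu=\Gamma\sigma$, and fix integers $R$, $M$ and $m_1>40n(s+4)$. We consider the media for which $(\gamma,\sigma,\mu)$ has $C^{m_1}$ norm at most $M$ and $\gamma,\sigma,\mu\geq1/M$. We extend these coefficients to a neighborhood of $\bar X$ with comparable bounds. All constants below are uniform in this class.

Fix an admissible pair of boundary type and $b\in\Cm^J$ with $\max|b_k|=1$. Our first goal is to show that
\begin{equation}\label{eq:lower}
f\mapsto\sum_kb_k\ell_k(H_f)\quad\mbox{has norm}\ \gtrsim K^{-s-1}\ \mbox{on}\ H^s(\dX;\Cm).
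\end{equation}

\paragraph{Inversion of $L$ on a packet.} Conjugate $L$ by the exponential in $\varphi_{\pi,\lambda}$, and set $x=y+hv$ with $h=\lambda^{-1/2}$. Then $\nabla$ becomes $\lambda(i\eta+h(iQv+\nabla_v))$. Taylor expansion of the coefficients turns $L$ into
\[
\lambda^2\big(\gamma(y)\eta\cdot\eta+hL_1+h^2L_2+h^3L_3+O(h^4)\big).
\]
The $L_j$ are differential operators in $v$ with polynomial coefficients, and the remainder has coefficients of polynomial growth. Since $\gamma(y)\eta\cdot\eta\gtrsim1$, we may invert this series modulo $h^4$.

We obtain $\pi_1$ in some $\Pc_{R_1}$, with the same $(y,\eta,Q)$ as $\pi$, such that $\Theta_k=(K/\lambda_k)^2\varphi_{\pi_1,\lambda_k}$ satisfies
\begin{equation}\label{eq:inv}
\|L\Theta_k-K^2\mu\varphi_{\pi,\lambda_k}\|_{L^2(X)}\lesssim1.
\end{equation}
Define $\Theta_k'$ from $\pi'$ in the same way, and put $\Theta=\sum b_k(\Theta_k-\Theta_k')$.

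\paragraph{The trace of $\Theta$.} We claim that, on $\dX$, $\Theta_k$ has a negligible inner product with $\Theta_l$ for $l\neq k$ and with every $\Theta'_l$. The first assertion follows from (O2), since $|\lambda_k-\lambda_l||\eta_\top|\gtrsim K^{11/16}$.

For the second we may assume that $|y-y'|<K^{-2/5}$. Then $|\eta-\eta'|\gtrsim\eps$ and $\big||\eta|^2-|\eta'|^2\big|\lesssim K^{-2/5}$. The components $\eta_\nu,\eta'_\nu$ along $\nu(y)$ have the same sign, because $|\eta_\nu|\gtrsim\eps^{1/2}$ and $|\eta-\eta'|\lesssim\eps$. Hence
\[
\eps^{1/2}|\eta_\nu-\eta_\nu'|\lesssim|\eta_\nu^2-\eta_\nu'^2|\lesssim|\eta_\top-\eta'_\top|+K^{-2/5}.
\]
It follows that $|\eta_\top-\eta'_\top|\gtrsim\eps^{3/2}$, and so $|\lambda_k\eta_\top-\lambda_l\eta'_\top|\gtrsim K^{13/16}$. Now (O2) proves the claim.

Pair $\Theta$ with a $\Theta_k$ for which $|b_k|=1$. By the claim and \eqref{eq:bnorms},
\begin{equation}\label{eq:trace}
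\|\Theta\|_{H^{1/2}(\dX)}^2\gtrsim K^{3/2}\eps^{1/2}.
\end{equation}

\paragraph{Green's formula.} Let $u$ solve \eqref{eq:opt} with $f=\bar\Theta|_{\dX}$. Since $\Theta$ and $\bar u$ have the same trace,
\[
\int_Xu\,L\Theta=\mathcal E-\int_{\dX}\bar\Theta\,\gamma\nabla\Theta\cdot\nu,\qquad
\mathcal E=\int_X\gamma\nabla u\cdot\nabla\bar u+\sigma|u|^2.
\]
By \eqref{eq:trace} and the trace theorem, $\mathcal E\gtrsim K^{3/2}\eps^{1/2}$.

Let $\beta=\gamma(y)\eta\cdot\nu(y)$, a real number. The two centers differ by $O(\eps)$, the packets have width $K^{-1/2}$, and $|\lambda_k-K|\leq K\eps$. Differentiating each packet, we therefore find
\[
\|\gamma\nabla\Theta\cdot\nu-iK\beta\Theta\|_{L^2(\dX)}\lesssim JK^{5/4}\eps,\qquad\|\Theta\|_{L^2(\dX)}\lesssim JK^{1/4}.
\]
The real part of the boundary integral is thus $O(J^2K^{3/2}\eps)$. This is $o(\mathcal E)$, because $J^2\eps^{1/2}\leq K^{-1/80}$.

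By \eqref{eq:inv}, $\int_XuL\Theta$ differs from $K^2\sum b_k\ell_k(\mu u)$ by $O(J\mathcal E^{1/2})$, which is again $o(\mathcal E)$. Consequently,
\[
\Big|\sum_kb_k\ell_k(H_f)\Big|\gtrsim K^{-1/2}\eps^{1/2},\qquad\mbox{while}\quad\|f\|_{H^s(\dX)}\lesssim JK^{s+1/4}.
\]
Since $\frac12+\frac1{16}+\frac1{40}+\frac14<1$, this proves \eqref{eq:lower}.

\paragraph{Uniformity in the medium.} By \eqref{eq:lower} and Lemma \ref{lem:ball}, the bound \eqref{eq:prob} holds for $H=H_f$, for each pair and each medium in our class. The energy estimate shows that $(\gamma,\sigma,\mu)\mapsto H_f$ is Lipschitz from $L^\infty$ to $L^2$, with constant $C\|f\|_{H^{1/2}}$.

A bounded subset of $C^{m_1}(\bar X)$ has an $r$-net in $L^\infty$ with at most $\exp(Cr^{-n/m_1})$ points \cite{KT}. For $r=K^{-s-4}$, this number is $e^{o(J)}$ by the choice of $m_1$. The argument of Lemma \ref{lem:a} now applies to the product of this net with a net of admissible pairs. We conclude by intersecting over $R$ and $M$.
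\end{proof}

Lemmas \ref{lem:lens}, \ref{lem:a} and \ref{lem:b} prove \eqref{eq:stablens}, with $m=m(n,s+3)$.

\subsection{Reconstruction of the speed and of the source}

\begin{lemma}\label{lem:speed}
If $c$ satisfies {\rm(S)} and $T>T_0(c)$, then $\|c-\tc\|_{L^2}\leq C\df(c,\tc)^{1/4}$ for all $\tc\in\mathfrak X_{m,M}$.
\end{lemma}

\begin{proof}
We may assume that $\df$ is small. For each $z=(y,\eta)\in Z$, the point $\tilde\Phi^Tz$ then lies outside $\bar X$. So the $\tc$-ray exits at a time $\tilde\tau<T$, at some point $\tilde y$.

Apply $\Phi^{\tilde\tau-T}$ to $\Phi^Tz$ and to $\tilde\Phi^Tz$. This shows that the $c$-ray is within $C\df$ of $\tilde y$ at time $\tilde\tau$. For $\tau\leq t\leq T$, the distance from that ray to $X$ is $\gtrsim(t-\tau)^2$. Hence
\begin{equation}\label{eq:times}
{\rm dist}_g(y,\tilde y)\leq\tilde\tau+C\df,\qquad\tilde\tau\leq\tau+C\df^{1/2}.
\end{equation}
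A minimizing $\tilde g$-geodesic between two boundary points stays in $\bar X$, since projection on $\bar X$ would shorten any excursion. It is therefore one of the segments just considered, and
\begin{equation}\label{eq:dist}
{\rm dist}_{\tilde g}\geq{\rm dist}_g-C\df\quad\mbox{on }\dX\times\dX.
\end{equation}

Next, $\tc$ is non-trapping. The unit covectors over $\bar X$ whose backward $\tc$-ray leaves $\bar X$ form a nonempty open set. This set is also compact, since it is the part of $\{\tilde\Phi^tz:z\in Z,\ 0\leq t\leq T\}$ lying over $\bar X$. By connectedness, it contains all unit covectors over $\bar X$.

Santal\'o's formula
\[
|S^{n-1}|\int_XF\,dV_g=\int_Z\int_0^{\tau(z)}F(x(t))\,dt\,|\eta\cdot\nu|\,dy\,d\eta
\]
thus holds for both metrics, with the same measure on $Z$. Write $\tilde g=\rho^2g$, where $\rho=c/\tc$. Taking $F=1$ for both metrics and using \eqref{eq:times}, we get
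\[
\int_X(\rho^n-1)\,dV_g\leq C\df^{1/2}.
\]
For $F=\rho$, the inner integral is the $\tilde g$-length of a $g$-geodesic. By \eqref{eq:dist} and (S), it is at least $\tau-C\df$. Hence
\[
\int_X(\rho-1)\,dV_g\geq-C\df.
\]
The lemma follows from the inequality $(\rho-1)^2\leq\rho^n-1-n(\rho-1)$.
\end{proof}

To recover the source we use observability under the geometric control condition \cite{RT,BLR}, applied on a large torus. It states that, for $T'>T_0(c)$, the solutions $v$ of the wave equation with Cauchy data supported in a fixed ball satisfy
\begin{equation}\label{eq:obs}
\|v(0)\|_{L^2}+\|\partial_tv(0)\|_{H^{-1}}\leq C\|v\|_{L^2((-T',T')\times(\Rm^n\setminus\bar X))}.
\end{equation}

Let $\hat q$ be the wave with speed $c$ and Cauchy data $(0,\tilde H)$. Then
\[
(\partial_t^2-c^2\Delta)(\tilde q-\hat q)=(\tc^2-c^2)\Delta\tilde q.
\]
The right-hand side is bounded in $H^{-1}$ by $C\|c-\tc\|_{C^1}\|\tilde H\|_{L^2}$. So $\tilde q-\hat q$ obeys the same bound in $L^2$ for $|t|\leq T$. Applying \eqref{eq:obs} to $q-\hat q$ and using \eqref{eq:ext}, we obtain, for arbitrary sources,
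\begin{equation}\label{eq:source}
\|H-\tilde H\|_{H^{-1}}\leq C\big(\delta+\|c-\tc\|_{C^1}\|\tilde H\|_{L^2}\big).
\end{equation}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Under (S), combine \eqref{eq:stablens} with Lemma \ref{lem:speed} and interpolate with the $C^m$ bound. This gives $\|c-\tc\|_{C^1}\leq C\delta^\theta$, after decreasing $\theta$. Then \eqref{eq:source} yields \eqref{eq:stabmain}, since $\delta$ is bounded.

Any pair $(\tc,\tilde H)$ satisfies the a priori bounds for some $M$. So $\delta=0$ implies that the lens data agree, and under (S) we are done.

Under (F) we use the lens rigidity theorem of Stefanov, Uhlmann and Vasy \cite{SUV}. It states that, for $n\geq3$, two smooth speeds with the same lens data coincide if they agree on $\dX$, if $\dX$ is strictly convex for both, and if one of them satisfies the foliation condition. The two boundary hypotheses hold because $c-1$ and $\tc-1$ vanish to infinite order on $\dX$. Thus $c=\tc$, and \eqref{eq:source} gives $H=\tilde H$.
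\end{proof}

\subsection{Smooth sources}

Differentiating the data in time amplifies the high frequencies of a smooth source. This replaces the roughness used above.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $A=-c^2\Delta$ and $\tilde A=-\tc^2\Delta$. Fix a countable dense set of points $z_0=(y,\eta)$ with $y\in X$ and $c(y)|\eta|=1$. For each of them, choose $\chi\in C_c^\infty(X)$ equal to $1$ near $y$, and put
\[
G_{z_0,\lambda}=\lambda^{n/4}\chi(x)e^{-\lambda|x-y|^2/2}\cos(\lambda\eta\cdot(x-y)).
\]
Let $U_{z_0,k}$ be the set of $H$ such that $\|aA^jH-G_{z_0,\lambda}\|_{L^2}<1/k$ for some $a\in\Rm$, $j\geq0$ and $\lambda\geq k$. This set is open. It is also dense. Indeed, $H+\lambda^{-r}G_{z_0,\lambda}$ tends to $H$ in any given $C^l$ norm if $r$ is large, and for $2j>r$ we have
\[
\lambda^{r-2j}A^j(H+\lambda^{-r}G_{z_0,\lambda})-G_{z_0,\lambda}\to0\quad\mbox{in }L^2.
\]
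Let $H$ belong to all the sets $U_{z_0,k}$, and let $(\tc,\tilde H)$ be as in the statement.

By \eqref{eq:ext}, $p=\tilde p$ outside $X$ for $|t|<T$. Take $T'\in(T_0(\tc),T)$. Apply \eqref{eq:obs}, for the speed $\tc$, to the centered difference quotients of order $2j$ in $t$ of $\tilde p$. Letting the step tend to zero, we find
\[
\tilde A^j\tilde H\in L^2(X),\qquad\|\tilde A^j\tilde H\|_{L^2}\leq C\|A^jH\|_{L^2},
\]
with $C$ independent of $j$. Moreover, $\Mf_T(c,A^jH)=\Mf_T(\tc,\tilde A^j\tilde H)$.

Suppose that $\df>0$. Since $D$ is continuous and vanishes at tangent directions, $D$ is positive and as small as we wish on some open subset of $Z$. The rays from this subset fill an open set of unit covectors, which contains one of our points $z_0=(y,\eta)$.

Lemma \ref{lem:ends}, with $N=1$, provides $\pi,\pi'$ with $z_\pi=z_0$ and $z_{\pi'}\neq(y,\pm\eta)$. Applied to the sources $aA^jH$ and $a\tilde A^j\tilde H$, it gives
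\[
\Big|\int aA^jH\,(\varphi_{\pi,\lambda}-\varphi_{\pi',\lambda})\Big|\leq C\lambda^{-1}\|aA^jH\|_{L^2}
\]
for all $a$, $j$ and $\lambda$. Hence $\int G_{z_0,\lambda}(\varphi_{\pi,\lambda}-\varphi_{\pi',\lambda})\to0$ along a sequence $\lambda\to\infty$. But by (O1) this integral tends to
\[
\tfrac12P(0,0)\int_{\Rm^n}e^{-|v|^2/2+iQv\cdot v/2}\,dv\neq0.
\]
Thus $\df=0$, and we conclude as in Theorem \ref{thm:main}.
\end{proof}

\section{Applications to quantitative photo-acoustic tomography}
\label{sec:appli}

\subsection{Finitely many illuminations}

We use the following result of Bal and Uhlmann \cite[Theorem 2.1 and Corollary 2.2]{BU}. Given a smooth real elliptic tensor $\alpha$, there are smooth boundary values $f_2,\ldots,f_I$ such that the corresponding solutions of $\nabla\cdot\alpha\nabla v_j=0$ satisfy
\begin{equation}\label{eq:BU}
\|\alpha-\tilde\alpha\|_{L^\infty}\leq C\sum_j\|v_j-\tilde v_j\|_{W^{2,\infty}}.
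\end{equation}
Here $\tilde\alpha$ ranges over a uniformly elliptic bounded subset of $C^2(\bar X)$, and $\tilde\alpha=\alpha$ on $\dX$. The reduction to \eqref{eq:BU} below is that of \cite[Section 5.1]{BU}.

\begin{proof}[Proof of Corollary \ref{cor:qpat}]
Let $\delta$ now denote the sum of all the misfits. Take $f_1=1$, so that $u_1>0$ on $\bar X$, and choose $f_2,\ldots,f_I$ as above for $\alpha=u_1^2\gamma$.

By Theorem \ref{thm:main}(b), the measurement with $f_0$ gives $\|c-\tc\|_{C^1}\leq C\delta^\theta$. By \eqref{eq:source}, the same bound holds for $H_{f_j}-\tilde H_{f_j}$ in $H^{-1}$. For $j\geq1$ these differences are bounded in $C^3(\bar X)$. By interpolation, their $C^2(\bar X)$ norms are bounded by a power of $\delta$.

The quotients $v_j=H_{f_j}/H_{f_1}$ solve $\nabla\cdot\alpha\nabla v_j=0$ with boundary values $f_j$. So \eqref{eq:BU} controls $\alpha-\tilde\alpha$. Finally,
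\[
-\nabla\cdot\alpha\nabla\frac1{u_1}=\frac{H_{f_1}}{\Gamma}\ \mbox{ in }X,\qquad\frac1{u_1}=1\ \mbox{ on }\dX.
\]
The energy estimate for this equation controls $u_1-\tilde u_1$ in $L^2$. It therefore controls the errors in $\gamma=\alpha/u_1^2$ and $\sigma=H_{f_1}/(\Gamma u_1)$. One more interpolation gives the result.
\end{proof}

\subsection{Redundant measurements and arbitrary speeds}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We show that the data determine the scattering matrix at almost every frequency. Put $\mu=\Gamma\sigma$.

\paragraph{Exceptional frequencies.} For $\zeta\in\Cm$, consider the operator
\[
B(\zeta)w=(-\Delta+\zeta c^{-2})\big(c^2\mu^{-1}Lw\big),\qquad B(\zeta):H^2_0(X)\to H^{-2}(X).
\]
The difference $B(\zeta)-B(0)$ is compact. For $\zeta>0$, G\aa rding's inequality gives
\[
\Re\langle B(\zeta)w,\mu w\rangle\geq a\|w\|_{H^2}^2-C\|w\|_{L^2}^2+\zeta\int_X\gamma\nabla w\cdot\nabla\bar w+\sigma|w|^2,
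\]
with $a>0$. So $B(\zeta)$ is invertible for large $\zeta$. By the analytic Fredholm theorem, it is invertible outside a discrete set. Fix $\omega>0$ such that $B(-\omega^2)$ is invertible.

\paragraph{Passage to a fixed frequency.} We use the following facts from scattering theory \cite{Me}. On compactly supported functions, the resolvent $\mathcal R(k)=(-\Delta-k^2c^{-2})^{-1}$, $\Im k>0$, extends continuously to $k=\pm\omega$. Moreover,
\[
\mathcal R(\omega)-\mathcal R(-\omega)=C_\omega EE^*,\qquad C_\omega\neq0.
\]
Here, for $g\in L^2(S^{n-1})$, $Eg$ is the solution of $(\Delta+\omega^2c^{-2})v=0$ in $\Rm^n$ with incoming amplitude $g$. Its outgoing amplitude is $S(\omega)g$, where $S(\omega)$ is the scattering matrix.

Let $q_f$ and $\tilde q_f$ be the two waves. By \eqref{eq:ext}, they agree outside $X$ for all times. For $\Im k>0$ we have
\[
\int_0^\infty e^{ikt}q_f(t)\,dt=\mathcal R(k)(c^{-2}H_f).
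\]
Letting $k\to\pm\omega$, we find that $Eg_f=\tilde E\tilde g_f$ outside $X$, where
\[
g_f=E^*(c^{-2}H_f),\qquad\tilde g_f=\tilde E^*(\tc^{-2}\tilde H_f).
\]
Comparing amplitudes, we get $g_f=\tilde g_f$ and $S(\omega)g_f=\tilde S(\omega)g_f$.

\paragraph{Density.} Suppose that $g$ is orthogonal to every $g_f$, and put $v=\overline{Eg}$. Then $\int_Xc^{-2}\mu vu=0$ for every smooth solution $u$ of $Lu=0$.

Solve $Lw=c^{-2}\mu v$ with $w=0$ on $\dX$. By Green's formula, $\gamma\nabla w\cdot\nu=0$ on $\dX$. So $w\in H_0^2(X)$ and $B(-\omega^2)w=0$. Hence $w=0$, and $v=0$ in $X$. By unique continuation $v=0$ everywhere, and so $g=0$.

The $g_f$ thus span a dense subspace, and $S(\omega)=\tilde S(\omega)$. A smooth compactly supported potential is determined by its scattering matrix at one energy; see \cite{SyU,No} for $n\geq3$ and \cite{Bu} for $n=2$. Applied to $\omega^2(1-c^{-2})$, this gives $c=\tc$.

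The wave $q_f-\tilde q_f$ now solves a single equation and vanishes outside $X$ for all times. Expand it in the Dirichlet eigenfunctions of $-c^2\Delta$ in a large ball. Each component vanishes on an open set, hence everywhere. Therefore $H_f=\tilde H_f$.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{BU} G.~Bal and G.~Uhlmann, \emph{Reconstruction of coefficients in scalar second-order elliptic equations from knowledge of their solutions}, Comm. Pure Appl. Math. 66 (2013); arXiv:1111.5051.

\bibitem{BLR} C.~Bardos, G.~Lebeau and J.~Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992).

\bibitem{Bu} A.~L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. 16 (2008).

\bibitem{Cr} C.~Croke, \emph{Rigidity and the distance between boundary points}, J. Differential Geom. 33 (1991).

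\bibitem{DRV} T.~Ding, K.~Ren and S.~Vall\'elian, \emph{A one-step reconstruction algorithm for quantitative photoacoustic imaging}, Inverse Problems 31 (2015).

\bibitem{Fe} A.~Feizmohammadi, \emph{Reconstruction of 1-D evolution equations and their initial data from one passive measurement}, preprint.

\bibitem{FK} A.~Feizmohammadi and K.~Krupchyk, \emph{Inverse spectral problems with sparse data and applications to passive imaging on manifolds}, preprint, 2025.

\bibitem{FH} D.~Finch and K.~Hickmann, \emph{Transmission eigenvalues and thermoacoustic tomography}, Inverse Problems 29 (2013).

\bibitem{HLO} T.~Helin, M.~Lassas and L.~Oksanen, \emph{An inverse problem for the wave equation with one measurement and the pseudorandom source}, Anal. PDE 5 (2012).

\bibitem{HLOS} T.~Helin, M.~Lassas, L.~Oksanen and T.~Saksala, \emph{Correlation based passive imaging with a white noise source}, J. Math. Pures Appl. 116 (2018).

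\bibitem{HK} B.~Hunt and V.~Kaloshin, \emph{Regularity of embeddings of infinite-dimensional fractal sets into finite-dimensional spaces}, Nonlinearity 12 (1999).

\bibitem{SRM} \emph{Inverse problems with a single random measurement}, preprint, arXiv:2612.13517, 2026.

\bibitem{KU} Y.~Kian and G.~Uhlmann, \emph{Determination of the sound speed and an initial source in photoacoustic tomography}, preprint, 2023.

\bibitem{KS} A.~Kirsch and O.~Scherzer, \emph{Simultaneous reconstructions of absorption density and wave speed with photoacoustic measurements}, SIAM J. Appl. Math. 72 (2012).

\bibitem{KM} C.~Knox and A.~Moradifam, \emph{Determining both the source of a wave and its speed in a medium from boundary measurements}, Inverse Problems 36 (2020).

\bibitem{KT} A.~N. Kolmogorov and V.~M. Tikhomirov, \emph{$\eps$-entropy and $\eps$-capacity of sets in function spaces}, Uspekhi Mat. Nauk 14 (1959).

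\bibitem{KK} P.~Kuchment and L.~Kunyansky, \emph{Mathematics of thermoacoustic tomography}, European J. Appl. Math. 19 (2008).

\bibitem{LLT} I.~Lasiecka, J.-L. Lions and R.~Triggiani, \emph{Nonhomogeneous boundary value problems for second order hyperbolic operators}, J. Math. Pures Appl. 65 (1986).

\bibitem{LPS} M.~Lassas, L.~P\"aiv\"arinta and E.~Saksman, \emph{Inverse scattering problem for a two dimensional random potential}, Comm. Math. Phys. 279 (2008).

\bibitem{LU} H.~Liu and G.~Uhlmann, \emph{Determining both sound speed and internal source in thermo- and photo-acoustic tomography}, Inverse Problems 31 (2015).

\bibitem{Me} R.~Melrose, \emph{Geometric Scattering Theory}, Cambridge University Press, 1995.

\bibitem{Mu} R.~G. Mukhometov, \emph{A problem of reconstructing a Riemannian metric}, Siberian Math. J. 22 (1981).

\bibitem{No} R.~G. Novikov, \emph{Multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$}, Funct. Anal. Appl. 22 (1988).

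\bibitem{Ra} J.~Ralston, \emph{Gaussian beams and the propagation of singularities}, in Studies in Partial Differential Equations, MAA Stud. Math. 23, 1982.

\bibitem{RT} J.~Rauch and M.~Taylor, \emph{Exponential decay of solutions to hyperbolic equations in bounded domains}, Indiana Univ. Math. J. 24 (1974).

\bibitem{SU1} P.~Stefanov and G.~Uhlmann, \emph{Thermoacoustic tomography with variable sound speed}, Inverse Problems 25 (2009).

\bibitem{SU2} P.~Stefanov and G.~Uhlmann, \emph{Recovery of a source term or a speed with one measurement and applications}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{SU3} P.~Stefanov and G.~Uhlmann, \emph{Instability of the linearized problem in multiwave tomography of recovery both the source and the speed}, Inverse Probl. Imaging 7 (2013).

\bibitem{SUV} P.~Stefanov, G.~Uhlmann and A.~Vasy, \emph{Boundary rigidity with partial data}, J. Amer. Math. Soc. 29 (2016).

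\bibitem{SyU} J.~Sylvester and G.~Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987).

\bibitem{ZA} J.~Zhang and M.~Anastasio, \emph{Reconstruction of speed-of-sound and electromagnetic absorption distributions in photoacoustic tomography}, Proc. SPIE 6086 (2006).

\end{thebibliography}
}
\end{document}
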